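\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Men}{\mathsf{M}}
\newcommand{\wh}[1]{\widehat{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{On distant paths and coarse separators\\ in surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{coarse Menger conjecture} asserts that two vertex sets in a graph are either joined by $k$ paths pairwise at distance more than $d$, or separated by $k-1$ balls whose radius depends only on $k$ and $d$. It is false in general, and whether it holds in planar graphs has been an open problem. We prove that it does, and more generally that it holds in graphs embeddable in any fixed surface.
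\end{abstract}

\section{Introduction}

\emph{Coarse graph theory}, put forward by Georgakopoulos and Papasoglu~\cite{GP}, asks which theorems of structural graph theory survive when a graph is viewed from far away. In this setting, the role of a small separator is played by a separator that is \emph{$(k,r)$-coverable}, that is, contained in a union of $k$ balls of radius $r$. Abrishami et al.~\cite{ACKPPR} showed that such separators govern coarse treewidth, just as small balanced separators govern treewidth. Classically, the theory of separators has a second half: by Menger's theorem, the only obstruction to a small separator is a family of disjoint paths. This paper concerns the coarse version of that statement.

The \emph{coarse Menger conjecture} of Albrechtsen, Huynh, Jacobs, Knappe, and Wollan~\cite{AHJKW} and of Georgakopoulos and Papasoglu~\cite{GP} says the following: for any vertex sets $S$ and $T$, either there are $k$ paths from $S$ to $T$ pairwise at distance more than $d$, or some $(k-1,\ell)$-coverable set meets all $S$--$T$ paths, where $\ell$ depends only on $k$ and $d$. Both groups proved it for $k=2$. Nguyen, Scott, and Seymour refuted it for $k=3$~\cite{NSS-counter}. Later they also refuted its \emph{weak} form, in which the number of balls may be any function of the parameters~\cite{NSS4}.

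What remained was the question, raised by Nguyen, Scott, and Seymour, of whether the conjecture holds in planar graphs and in graphs of bounded genus. They proved it for plane graphs in which all of $S\cup T$ lies on one face~\cite{NSS6}, and for graphs of bounded pathwidth~\cite{NSS5}. Bla\v{z}ej, Pilipczuk, and Protopapas~\cite{BPP} proved the weak form in graphs of bounded genus, and Liu~\cite{Liu} proved it in classes excluding a minor. Our main result answers the question with the exact number of balls.

\begin{theorem}\label{thm:main}
For all $g,k,d\in\N$ with $k\geq1$ there is $\ell\in\N$ such that the following holds. Let $G$ be a graph of Euler genus at most $g$ and let $S,T\subseteq V(G)$. Then either there are $k$ paths from $S$ to $T$ pairwise at distance more than $d$, or there is a $(k-1,\ell)$-coverable set that meets every $S$--$T$ path.
\end{theorem}

The number $k-1$ cannot be lowered, as shown by a disjoint union of $k-1$ paths. Moreover, bounded genus cannot be replaced by the exclusion of a minor, because the conjecture already fails in graphs of bounded treewidth~\cite{NSS-counter,NSS5}.

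At a high level, we place the terminals on the boundary of the surface and use induction on its topology. We first show that the coarse Menger property survives the identification of two vertices. This allows us to cut the surface along any curve that meets few vertices. If no such cut simplifies the surface, then every hole is surrounded by a long annulus, and the part outside these annuli is so well connected that distant paths are easy to find there.

The main difficulty is to cross an annulus without losing a single path. By duality, the obstruction is a closed curve that winds around the annulus $q$ times and passes through the graph in fewer than $jq$ short stretches, where $j$ is the number of paths sought. Uncrossing gives a curve that winds once and has fewer than $j$ stretches, but these may now be arbitrarily long. We show by a charging argument that long stretches create more surplus than they consume, so some curve has both few and short stretches.

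\paragraph*{Relation to earlier work.}
We use two known theorems as black boxes: the one-face case~\cite{NSS6}, which is the base of our induction, and the bound on the asymptotic dimension of embedded graphs~\cite{BBEGLPS}. The scheme of cutting along short curves follows Robertson and Seymour~\cite{RS7}. Describing paths by potentials on faces is the method of Schrijver~\cite{Schrijver}. Lemma~\ref{lem:exchange} is a version of Pym's linkage theorem~\cite{Pym} for distant paths, and its proof by stable matchings follows Fleiner~\cite{Fleiner}.

\paragraph*{Further research.}
Our bound on $\ell$ is very large, and we do not know whether $\ell$ can be taken linear in $d$ for fixed $g$ and $k$. It would also be interesting to characterize the minor-closed classes in which the conjecture holds.

\section{Preliminaries}

\paragraph*{Graphs.}
All graphs are finite. Diameters of vertex sets are measured in the whole graph. An $S$--$T$ path may consist of a single vertex. A set \emph{separates} $S$ from $T$ if it meets every $S$--$T$ path. A family of paths is \emph{$d$-scattered} if any two of them are at distance more than $d$.

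We say that $(G,S,T)$ \emph{satisfies $\Men(k,d,\ell)$} if the conclusion of Theorem~\ref{thm:main} holds for it. For a nondecreasing function $f\colon\N^2\to\N$ and a set $X\subseteq V(G)$, the pair $(G,X)$ is \emph{$f$-Menger} if $(G,S,T)$ satisfies $\Men(k,d,f(k,d))$ for all $S,T\subseteq X$, $k\geq1$, and $d\geq 0$. This property is preserved by disjoint unions: take a largest $d$-scattered family in each summand and add up the separators.

If $Z$ is a union of $n$ balls of radius $r$, then every component of $G[Z]$ has diameter at most $n(2r+1)$. Contracting connected sets and applying Menger's theorem gives the following.

\begin{lemma}\label{lem:quotient}
Let $\Pp$ be a family of disjoint connected vertex sets, each of diameter at most $\rho$. Then either a $(k-1,\rho)$-coverable set separates $S$ from $T$, or there are $k$ disjoint $S$--$T$ paths such that no member of $\Pp$ meets two of them.
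\end{lemma}

\paragraph*{Surfaces.}
A \emph{surface} $\Sigma$ is obtained from a closed connected surface $\wh\Sigma$ by removing finitely many open discs with disjoint closures. These discs are the \emph{holes}, and their boundaries are the \emph{cuffs}. A graph drawn in $\Sigma$ meets the cuffs only in vertices. When we use a cycle of the graph as a cuff, we push the cuff slightly off its edges. A curve is \emph{normal} if it meets the graph only in vertices, and its \emph{length} is the number of these vertices.

For a graph drawn in an annulus, a \emph{ring} is a noncontractible cycle. We use the following standard facts. There are $n$ disjoint rings if and only if every normal curve joining the cuffs has length at least $n$. In that case we can peel off disjoint rings $C_1,\dots,C_n$ starting from either cuff, the first $n$ \emph{layers} at this cuff. Every vertex of $C_s$ is joined to the cuff by a normal curve of length at most $s$. Further, $C_s$ lies between the cuff and the $s$th ring of any sequence of disjoint rings listed from this cuff, possibly touching that ring.

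\paragraph*{Known results.}
We will need the following two theorems.

\begin{theorem}[\cite{NSS6}]\label{thm:disc}
There is a function $f$ such that $(G,X)$ is $f$-Menger whenever $G$ is drawn in a disc and $X$ is the set of vertices on its cuff.
\end{theorem}

\begin{theorem}[\cite{BBEGLPS}]\label{thm:asdim}
For all $g,R\in\N$ there is $R'\in\N$ such that the vertex set of every graph of Euler genus at most $g$ can be partitioned into sets of diameter at most $R'$, colored with three colors so that any two sets of the same color are at distance more than $R$.
\end{theorem}

\section{Main proof}

\subsection{General reductions}

We start with the lemma that allows us to cut surfaces.

\begin{lemma}\label{lem:identify}
For every $f$ there is $f'$ such that the following holds. Suppose $(G',X')$ is $f$-Menger and $G$ is obtained from $G'$ by identifying two vertices $u,v\in X'$. Then $(G,X)$ is $f'$-Menger, where $X$ is the image of $X'$.
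\end{lemma}
\begin{proof}
Let $S,T\subseteq X$ and let $S',T'$ be their preimages. Assume that $G$ has no $d$-scattered family of $k$ paths from $S$ to $T$.

We first show that for all $x,y\in\{u,v\}$, the graph $G'$ has no $2d$-scattered family of $k+1$ paths from $S'\cup\{x\}$ to $T'\cup\{y\}$. Suppose it has one. If $x\neq y$, one path starts at $x$, and a different path ends at $y$, then we concatenate these two in $G$. The other paths are at distance more than $d$ from both $u$ and $v$, so we obtain $k$ paths that are $d$-scattered in $G$, a contradiction. In all other cases, there is $z\in\{u,v\}$ that lies on every path of the family starting at $x$ or ending at $y$. At most one path is within distance $d$ of $z$. After discarding it, we are left with at least $k$ paths from $S'$ to $T'$ that are $d$-scattered in $G$, again a contradiction.

So for each of the four pairs $(x,y)$, some $k$ balls of radius $f(k+1,2d)$ separate $S'\cup\{x\}$ from $T'\cup\{y\}$ in $G'$. Let $Z$ consist of $u$, $v$, and the vertices of all these balls. The components of $G'[Z]$ have diameter at most some $\rho$ depending only on $f,k,d$. Let $U$ and $V$ be the components containing $u$ and $v$.

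Suppose $U=V$. Then every $(d+\rho)$-scattered family in $G'$ is $d$-scattered in $G$. Hence $k-1$ balls of radius $f(k,d+\rho)$ separate $S'$ from $T'$ in $G'$. With radii increased by $\rho$, they separate $S$ from $T$ in $G$.

Suppose $U\neq V$. Apply Lemma~\ref{lem:quotient} in $G$ to the components of the image of $Z$. If we obtain a separator, we are done. Otherwise we obtain $k$ paths, at most one of which meets $U\cup V$. We turn them into $k+1$ paths in $G'$ as follows.
\begin{itemize}[nosep]
\item If no path meets $U\cup V$, add the one-vertex path $v$.
\item If a path first enters $U\cup V$ in $U$ and last leaves it from $U$, reroute it within $U$ and add the one-vertex path $v$.
\item If a path first enters $U\cup V$ in $U$ and last leaves it from $V$, replace it by two paths, one ending at $u$ through $U$ and one starting at $v$ through $V$.
\end{itemize}
The remaining cases are symmetric. For one of the four pairs $(x,y)$, we now have $k+1$ paths from $S'\cup\{x\}$ to $T'\cup\{y\}$ such that no component of $G'[Z]$ meets two of them. Then $k$ balls contained in $Z$ cannot meet them all, a contradiction.
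\end{proof}

Suppose we cut a surface along a bounded number of normal curves of bounded length. Every vertex on these curves splits into boundedly many copies, all of which lie on cuffs. So the original graph is recovered by boundedly many applications of Lemma~\ref{lem:identify}. In particular, together with Theorem~\ref{thm:disc} we obtain the following.

\begin{lemma}\label{lem:short-annulus}
For every $n$ there is $f$ such that $(G,X)$ is $f$-Menger whenever $G$ is drawn in an annulus whose cuffs are joined by a normal curve of length at most $n$, and $X$ is the set of vertices on the cuffs.
\end{lemma}

Next, we reduce the number of terminals.

\begin{lemma}\label{lem:few}
For all $g,k,\ell_0$ there is $\ell$ such that the following holds for every $d$. Let $G$ have Euler genus at most $g$ and let $S,T\subseteq V(G)$. If $(G,S_0,T_0)$ satisfies $\Men(k,d,\ell_0)$ for all $k$-element sets $S_0\subseteq S$ and $T_0\subseteq T$, then $(G,S,T)$ satisfies $\Men(k,d,\ell)$.
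\end{lemma}
\begin{proof}
Put $t=k(2k-1)$ and $\rho=(k-1)\binom{t}{k}^2(2\ell_0+1)$. Apply Theorem~\ref{thm:asdim} with $R=4k(2\rho+1)+2\rho$. For $\tau\in\{1,\dots,2k-1\}$, define a partition $\Pp_\tau$ of $V(G)$ as follows. First take the neighborhoods of radius $\tau(2\rho+1)$ of the sets of color~$1$. Then take what remains of the neighborhoods of the same radius of the sets of color~$2$, and then what remains of the sets of color~$3$. Finally, split every part into its components. All parts have diameter at most some $\ell$ depending only on $g,k,\ell_0$.

Consider a ball of radius $\rho$. For each of the colors $1$ and $2$, at most one set of this color is within distance $(2k-1)(2\rho+1)$ of the ball, and the neighborhood of this set splits the ball for at most one $\tau$. So the ball lies in a single part of $\Pp_\tau$ for all but at most two values of $\tau$.

Assume that $(G,S,T)$ does not satisfy $\Men(k,d,\ell)$. By Lemma~\ref{lem:quotient}, for every $\tau$ there are $k$ paths from $S$ to $T$ such that no part of $\Pp_\tau$ meets two of them. Let $S_1\subseteq S$ and $T_1\subseteq T$ consist of the first and the last vertices of all these paths, so $|S_1|,|T_1|\leq t$. Any $k-1$ balls of radius $\rho$ lie in parts of one common $\Pp_\tau$. Hence no $(k-1,\rho)$-coverable set separates $S_1$ from $T_1$.

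For every pair of $k$-element sets $S_0\subseteq S_1$ and $T_0\subseteq T_1$, choose $k-1$ balls of radius $\ell_0$ separating them. Let $Z$ be the union of all these balls. The components of $G[Z]$ have diameter at most $\rho$. By Lemma~\ref{lem:quotient}, there are $k$ disjoint $S_1$--$T_1$ paths such that no component meets two of them. One of these paths avoids the $k-1$ balls chosen for their ends, a contradiction.
\end{proof}

The last general tool combines two scattered families.

\begin{lemma}\label{lem:exchange}
Let $\Pp$ and $\Qq$ be $3D$-scattered families of oriented paths in a graph. Then there is a $D$-scattered family of oriented paths such that
\begin{itemize}[nosep]
\item the first vertex of every path of $\Pp$ is the first vertex of a new path;
\item the last vertex of every path of $\Qq$ is the last vertex of a new path; and
\item every new path belongs to $\Pp\cup\Qq$, or leads from the first vertex of a path of $\Pp$ to the last vertex of a path of $\Qq$.
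\end{itemize}
\end{lemma}
\begin{proof}
A \emph{contact} between $P\in\Pp$ and $Q\in\Qq$ is a pair of vertices $p\in P$ and $q\in Q$ at distance at most $D$. Contacts are the edges of a bipartite multigraph on $\Pp$ and $\Qq$. Let $P$ prefer contacts with earlier $p$, and let $Q$ prefer contacts with later $q$, with ties broken arbitrarily. Take a stable matching. For every matched contact $(p,q)$, form the walk that follows $P$ up to $p$, then a shortest path to $q$, and then the rest of $Q$. Keep the unmatched paths whole.

It suffices to show that these walks are $D$-scattered. Each added shortest path lies within distance $D$ of both paths it joins, so it is at distance more than $D$ from all other walks. Suppose that retained vertices $x\in P\in\Pp$ and $y\in Q\in\Qq$ lie on different walks and form a contact. By stability and symmetry, we may assume that $P$ prefers its matched contact $(p,q)$ to $(x,y)$. Since $x$ is retained, this forces $x=p$. Then $q$ and $y$ are within distance $2D$ and lie on different paths of $\Qq$, a contradiction.
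\end{proof}

\subsection{Leaving a cuff}

Suppose that $G$ is drawn in a surface, $|S|=|T|=k$, and $S\cup T$ is exactly the set of vertices on the cuffs. Let $S_i$ and $T_i$ be the parts of $S$ and $T$ on the $i$th cuff, and put $j_i=|S_i|-|T_i|$. We show that the terminals on one cuff can be paired up close to it, except for $|j_i|$ of them, which can be led far away. In an annulus around a hole, \emph{inside} a ring means on the side of the hole or on the ring itself.

\begin{lemma}\label{lem:stubs}
For all $k,D\geq1$ and $m\geq(k+1)(D+1)$ there is $\ell$ such that the following holds. Suppose the $i$th cuff bounds an annulus with layers $C_1,\dots,C_{m+D}$ at this cuff. Then either a $(k-1,\ell)$-coverable set separates $S$ from $T$, or there is a $D$-scattered family of paths in $G$ that has every vertex of $S_i\cup T_i$ as an end and consists of
\begin{itemize}[nosep]
\item $S_i$--$T_i$ paths lying inside $C_{k(D+1)}$, called \emph{caps}; and
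\item $|j_i|$ paths that lie inside $C_m$ and join $C_m$ to $S_i$ if $j_i>0$, or to $T_i$ if $j_i<0$, called \emph{stubs}.
\end{itemize}
\end{lemma}
\begin{proof}
Let $G_1$ be the part of $G$ inside $C_{m+D}$, and let $Y=V(C_{m+D})$. Apply Lemma~\ref{lem:short-annulus} to $G_1$, asking for a $3D$-scattered family of $|S_i|$ paths from $S_i$ to $T_i\cup Y$. If we obtain $|S_i|-1$ balls instead, then together with $S\setminus S_i$ they separate $S$ from $T$ in $G$, and we are done. So we may assume that such a family exists. Symmetrically, there is one with $|T_i|$ paths from $S_i\cup Y$ to $T_i$.

By Lemma~\ref{lem:exchange}, there is a family that is $D$-scattered in $G_1$, has every vertex of $S_i\cup T_i$ as an end, and consists of $S_i$--$T_i$ paths and of paths joining a terminal to $Y$. For now we call them caps and stubs. Choose such a family with as few stubs as possible, where every stub meets $Y$ only in its end.

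Each cap $P$, together with an arc of the cuff, bounds a closed disc $\Delta(P)$ in the annulus; for a one-vertex cap, this is a point. This disc contains no stub. Order the caps so that those contained in $\Delta(P)$ precede $P$. For $s=1,2,\dots$, replace the $s$th cap $P$ by a path with the same ends that lies in $\Delta(P)$, lies inside $C_{s(D+1)}$, and is contained in $P\cup C_{s(D+1)}$. The family remains $D$-scattered. Indeed, every path of $G_1$ leaving $\Delta(P)$ meets $P$, and the caps contained in $\Delta(P)$ already lie inside $C_{(s-1)(D+1)}$. There are at most $k$ caps, so in the end all of them lie inside $C_{k(D+1)}$.

Suppose there is both a stub with an end in $S_i$ and a stub with an end in $T_i$. Then two such stubs are cyclically consecutive, and the sector between them contains a subpath of $C_{(k+1)(D+1)}$ that joins them. This subpath is at distance more than $D$ from all caps. It is also at distance more than $D$ from all other stubs, since every path leaving the sector meets one of its two stubs. So we can replace the two stubs by one cap, contradicting minimality.

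Hence there are exactly $|j_i|$ stubs, all of the required type. Truncate each at its first vertex on $C_m$. A path of length at most $D$ that starts inside $C_m$ stays in $G_1$, so the family is $D$-scattered in $G$.
\end{proof}

\subsection{Crossing an annulus}

The next lemma is the heart of the proof. It connects stubs coming from the two ends of an annulus.

\begin{lemma}\label{lem:annulus}
For all $j\geq1$ and $d\in\N$ there are $D$ and $\ell$ such that for every $a\geq2$ and every sufficiently large $m$ the following holds. Let $G$ be drawn in an annulus, and suppose that the layers $C_1,\dots,C_m$ at one cuff and $C'_1,\dots,C'_m$ at the other are pairwise disjoint. Let $\Aa$ be a $D$-scattered family of $j$ paths from the first cuff to $C_m$, and let $\Bb$ be a $D$-scattered family of $j$ paths from the second cuff to $C'_m$, each path meeting its cuff and its ring only in its ends. Let $H$ be the union of these paths and of the part of $G$ between $C_a$ and $C'_a$, including these two rings. Then either
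\begin{itemize}[nosep]
\item $H$ contains $j$ paths joining the cuffs that are $d$-scattered in $G$; or
\item some $(j-1,\ell)$-coverable set meets every path of $G$ that joins the cuffs.
\end{itemize}
\end{lemma}
\begin{proof}
If no path of $G$ joins the cuffs, the second outcome holds. Otherwise some path joins $C_m$ to $C'_m$ between these rings, which settles the case $j=1$. So assume that $j\geq2$ and that some path of $G$ joins the cuffs. Put
\[
r_0=d+1,\qquad r_{s+1}=5jr_s^5,\qquad D=r_2,\qquad \ell=r_3,
\]
and suppose that both outcomes fail.

The two \emph{zones} are the closed regions between the first cuff and $C_a$, and between the second cuff and $C'_a$. All edges outside $H$ lie in the zones. An \emph{$r$-curve} is a directed closed curve that alternates between
\begin{itemize}[nosep]
\item \emph{links}, which are walks in $G$ with at most $r$ vertices; and
\item arcs that avoid $V(G)$ and the edges of $H$, but may cross other edges.
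\end{itemize}
An $r$-curve with $n$ links and winding number $q$ is \emph{deficient} if $n<jq$.

\begin{claim}\label{clm:dual}
There is a deficient $r_0$-curve.
\end{claim}
\begin{claimproof}
Lift $G$ to the universal cover of the annulus, which is a strip, and let $\sigma$ be the generating translation. We look for an integer function $\varphi$ on the faces of the lift such that
\begin{itemize}[nosep]
\item $\varphi(\sigma F)=\varphi(F)+j$ for every face $F$;
\item $\varphi(F)=\varphi(F')$ if $F$ and $F'$ share an edge that is not in the lift of $H$; and
\item $|\varphi(F)-\varphi(F')|\leq1$ if $F$ and $F'$ are incident with vertices at distance at most $d$.
\end{itemize}
This is a finite system of difference constraints, and a negative cycle in it is a deficient $r_0$-curve. So it suffices to show that there is no solution.

Suppose $\varphi$ is a solution. For an integer $c$, let $E_c$ be the finite set of edges with $\varphi\leq c$ on one side and $\varphi>c$ on the other. These edges lie in the lift of $H$. Every interior vertex has even degree in $E_c$, while the sum of the degrees on each boundary line is odd. Hence $E_c$ contains a path joining the two boundary lines. For $c<c'$, every vertex of $E_c$ is incident with a face of value at most $c$, and every vertex of $E_{c'}$ with a face of value at least $c+2$. So $E_c$ and $E_{c'}$ are at distance more than $d$. Since $\sigma E_c=E_{c+j}$, the projections of $E_0,\dots,E_{j-1}$ give the first outcome.
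\end{claimproof}

\begin{claim}\label{clm:shallow}
A deficient $D$-curve that meets the first zone also meets $C_m$. The same holds for the second zone and $C'_m$.
\end{claim}
\begin{claimproof}
Otherwise the curve lies in the annulus between the first cuff and $C_m$. The lifts of the paths of $\Aa$ cut the cover of this annulus into sectors, which we number consecutively. Consecutive lifts project to different paths, as $j\geq2$, so the lift of a link meets at most one of them. Thus the sector number changes by at most $1$ along a link, and it does not change along an arc. Along the whole curve it changes by $jq$, so $n\geq jq$.
\end{claimproof}

\begin{claim}\label{clm:main}
Let $s\leq2$ and let $\gamma$ be a deficient $r_s$-curve. Then $\gamma$ meets a zone. If $s\leq1$, then there is a deficient $r_{s+1}$-curve that meets fewer zones than $\gamma$.
\end{claim}
\begin{claimproof}
Write $r=r_s$ and $L=5jr^3$. Replace $\gamma$ by a deficient $r$-curve that meets no additional zone and, subject to this, makes as few visits to faces as possible. Let it have $n$ links and winding number $q$.

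If $\gamma$ visited a face twice, we could split it there into two $r$-curves. If two links had the same vertex in the same position, we could split $\gamma$ into two $r$-curves by exchanging the remainders of these links. In both cases the numbers of links and the winding numbers add up, so one of the two curves would be deficient. Hence $\gamma$ visits every face at most once and every vertex at most $r$ times.

Thicken the vertices to small discs and the edges to bands. Put $\gamma$ in general position so that it crosses itself only in vertex discs, and where an arc crosses the band of an edge outside $H$. Smooth all crossings in the way that respects the orientation. We obtain disjoint simple closed curves, called \emph{circles}, whose winding numbers sum to $q$. So at least $q$ circles are noncontractible, and these are linearly ordered. A noncontractible circle is \emph{central} if it meets no zone.

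At most $(a+1)(r+1)$ noncontractible circles meet the first zone. Indeed, consider the last of them. It either visits a vertex of $C_a$ or lies inside $C_a$. Hence some normal curve of length at most $a$ from $C_a$ to the cuff meets all of them, counting a vertex disc as part of the curve. Each of its vertex discs meets at most $r$ circles, and each of its faces at most one. So there are at least $q-z$ central circles, where $z=2(a+1)(r+1)$ if $\gamma$ meets a zone and $z=0$ otherwise.

A central circle crosses no edge, so the vertices it visits meet every path of $G$ joining the cuffs. Every link \emph{starts} on exactly one circle, namely the one that contains its entry from a face. If $p$ links start on a central circle, then the vertices it visits form at most $\max(p,1)$ connected sets. As the second outcome fails, every central circle on which fewer than $j$ links start visits more than $L$ vertices. Call such a circle \emph{poor}. Every other central circle \emph{reserves} $j$ links that start on it. A link that is not reserved is \emph{free}.

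Say that a link \emph{meets} a circle if they visit a common vertex. A link meets at most $r^2$ circles, and if it meets two central circles, then it meets all central circles between them. Therefore
\begin{equation}\label{eq:reserved}
\text{every central circle meets at most $(2r^2+1)j\leq 3jr^2$ reserved links.}
\end{equation}
A poor circle meets more than $L/r=5jr^2$ links, so it meets at least $2jr^2$ free links. Since each link meets at most $r^2$ circles, the number $\nu$ of free links is at least $2j$ times the number of poor circles. Counting reserved and free links, we get
\[
jq>n\geq j(q-z)+\nu/2,\qquad\text{and so}\qquad \nu<2jz.
\]
In particular $z>0$. This proves the first assertion.

Now let $s\leq1$. By symmetry, suppose that $\gamma$ meets the first zone. By Claim~\ref{clm:shallow} it meets $C_m$. Arcs do not cross edges of $H$, so each of $C_a,\dots,C_m$ is met by a link. The number $\nu$ is bounded independently of $m$, and each link has at most $r$ vertices. So, as $m$ is large, there is $t$ with $a<t-L$ and $t+L<m$ such that no free link has a vertex in the closed region between $C_{t-L}$ and $C_{t+L}$.

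Take a link meeting $C_t$. It is reserved by some central circle $c$. By~\eqref{eq:reserved}, the circle $c$ visits at most $3jr^3$ vertices of this region, one of which is within distance $r$ of $C_t$. Since $3jr^3+r<L$, it cannot reach $C_{t-L}$ or $C_{t+L}$. So $c$ lies strictly between $C_a$ and $C_m$, and it visits at most $L$ vertices.

Return to $\gamma$, and smooth only those crossings that $c$ passes through. This splits $\gamma$ into closed curves, one of which is $c$, while each of the others lies on one side of $c$. The only links that change are those meeting $c$. There are at most $Lr$ of them, with at most $Lr^2=r_{s+1}$ vertices in total, counted with repetitions.

A resulting curve that is a closed walk in $G$ has winding number $0$, as otherwise its vertex set would give the second outcome. All other resulting curves are $r_{s+1}$-curves. They have $n$ links in total and their winding numbers sum to $q$, so one of them is deficient. It does not meet both the first zone and $C_m$, because $c$ separates these. As $r_{s+1}\leq D$, Claim~\ref{clm:shallow} shows that it avoids the first zone. It also avoids the second zone if $\gamma$ does.
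\end{claimproof}

Starting from Claim~\ref{clm:dual} and applying Claim~\ref{clm:main} at most twice, we obtain a deficient $r_2$-curve that meets no zone. This contradicts Claim~\ref{clm:main}.
\end{proof}

\subsection{The induction}

With these tools in place, we can treat all surfaces.

\begin{lemma}\label{lem:surface}
For every surface $\Sigma$ there is $f$ such that $(G,X)$ is $f$-Menger whenever $G$ is drawn in $\Sigma$ and $X$ is the set of vertices on the cuffs.
\end{lemma}
\begin{proof}
Let $\wh\Sigma$ have Euler genus $g$, and let $b\geq1$ be the number of holes. We use induction on $(g,b)$ in the lexicographic order. The case of a disc is Theorem~\ref{thm:disc}, so assume that $\Sigma$ is not a disc.

Fix $k$ and $d$. By Lemma~\ref{lem:few}, it suffices to consider sets $S,T\subseteq X$ with $|S|=|T|=k$. After shrinking the holes, we may assume that $X=S\cup T$. Define $S_i,T_i,j_i$ as before. We assume that no $(k-1,\ell)$-coverable set separates $S$ from $T$, for a sufficiently large $\ell=\ell(\Sigma,k,d)$, and we construct the paths.

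Choose $D>d$ large enough for Lemma~\ref{lem:annulus} with every $j\leq k$, and put
\[
N=(3b+3g+1)(k+2)(D+1),\qquad w=2Nk+d+1,\qquad a=3w+(k+1)(D+1).
\]
Choose $m>a$ large enough for Lemma~\ref{lem:annulus} with this $a$ and every $j\leq k$. Finally, put
\[
m'=m+D+1,\qquad M=2m'+Nk+1,\qquad \lambda=Nk+2k,\qquad \Lambda=2M+\lambda+3.
\]

By our assumption, Lemma~\ref{lem:stubs} always returns paths. The same holds for Lemma~\ref{lem:annulus} when it is applied with $j=|j_i|$ to an annulus that has the $i$th cuff as one of its cuffs. Indeed, suppose for instance that $j_i>0$ and that $j_i-1$ balls meet all paths across the annulus. Together with $T_i$ and $S\setminus S_i$, they separate $S$ from $T$, using $(j_i-1)+|T_i|+(k-|S_i|)=k-1$ balls in total.

Suppose first that $\Sigma$ is an annulus. If a normal curve of length at most $\Lambda$ joins the cuffs, we use Lemma~\ref{lem:short-annulus}. Otherwise the first $m'$ layers at the two cuffs are disjoint, and we apply Lemma~\ref{lem:stubs} at both cuffs. Note that $j_1=-j_2$. If $j_1\neq0$, then Lemma~\ref{lem:annulus} joins the stubs into $|j_1|$ paths from $S$ to $T$. These paths consist of parts of stubs and of vertices between $C_a$ and $C'_a$, so they are at distance more than $d$ from the caps. Together with the caps, they form the required family.

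From now on, $g>0$ or $b\geq3$. A \emph{short system} is a connected union of at most three simple normal curves in $\Sigma$, each of length at most $\Lambda$. If cutting along some short system leaves only surfaces that precede $\Sigma$ in our order, we are done by induction and Lemma~\ref{lem:identify}. So assume there is no such system. Then
\begin{equation}\label{eq:star}
\text{every short system lies in a closed disc of $\wh\Sigma$ that meets at most one hole.}
\end{equation}
Indeed, if a short system $K$ contains a curve that is noncontractible in $\wh\Sigma$, then all pieces have smaller genus. Otherwise $K$ lies in a disc, and each piece has one cuff more than the number of its holes untouched by $K$. Some piece has genus $g$ and at least $b$ cuffs. It contains $b-1$ untouched holes, and its complement lies in the required disc.

For each $i$, choose a closed disc $\Delta_i\subseteq\wh\Sigma$ that contains the $i$th hole, meets no other hole, and is bounded by a normal curve of length at most $\lambda$. The hole itself gives such a disc. Choose $\Delta_i$ to contain as many vertices and edges of $G$ as possible.

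\begin{claim}\label{clm:discs}
There are pairwise disjoint closed discs, the $i$th of which is bounded by a cycle of $G$, contains $\Delta_i$, and contains $M$ disjoint cycles surrounding $\Delta_i$.
\end{claim}
\begin{claimproof}
Let $B_i$ be the union of $\Delta_i$ and the closures of all faces that can be reached from its boundary by a normal curve of length at most $M+1$. Since $g>0$ or $b\geq3$, a disc that contains the boundary of $\Delta_i$ and meets at most one hole contains $\Delta_i$. So by~\eqref{eq:star}, no normal curve of length at most $\Lambda$ joins two of the discs $\Delta_i$, and the sets $B_i$ are pairwise disjoint.

Take a breadth-first search tree of normal curves starting from $\Delta_i$. It shows that the fundamental group of $B_i$ is generated by loops, each of which lies in the union of $\Delta_i$ and a short system containing its boundary. By~\eqref{eq:star}, these loops are contractible in $\wh\Sigma$ with the other holes removed. Hence $B_i$ becomes a disc after we add those components of its complement that are discs without holes. These discs are pairwise disjoint. Every normal curve from $\Delta_i$ to the boundary of its disc has length more than $M$, which gives the cycles.
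\end{claimproof}

Removing the hole from the $i$th disc leaves an annulus $A_i$. Let $C_{i,1},\dots,C_{i,m'}$ be its layers at the hole, and let $C'_{i,1},\dots,C'_{i,m'}$ be its layers at the other cuff. So $C'_{i,1}$ is the boundary cycle, and all these rings are disjoint. Put $R_i=C'_{i,m'}$. More than $Nk$ disjoint cycles surrounding $\Delta_i$ lie strictly inside $R_i$. Let $G^-$ be obtained from $G$ by deleting everything strictly inside the rings $R_i$.

A \emph{routing} is a family of disjoint paths in $G^-$ that meet the rings $R_i$ only in their ends, each leading from a ring with $j_i>0$ to a ring with $j_i<0$, such that exactly $N|j_i|$ paths have an end on $R_i$. Routings correspond to integral flows of value $n_0=N\sum_{j_i>0}j_i\leq Nk$ in the following network. Vertices of $G^-$ have capacity $1$. A source feeds each ring with $j_i>0$ through an arc of capacity $Nj_i$, and each ring with $j_i<0$ feeds a sink through an arc of capacity $N|j_i|$.

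\begin{claim}
There is a routing.
\end{claim}
\begin{claimproof}
Otherwise, by the max-flow min-cut theorem, there are $i\neq i'$ and a set $Z$ of fewer than $Nk$ vertices that meets every $R_i$--$R_{i'}$ path of $G^-$ internally disjoint from all the rings $R_h$. For $h\in\{i,i'\}$, choose a cycle that avoids $Z$, surrounds $\Delta_h$, and lies strictly inside $R_h$. For every other $h$, choose a layer $C'_{h,s}$ with $s<m'$ that avoids $Z$. Delete everything strictly inside the chosen cycles. In the remaining graph, $Z$ separates the cycles chosen for $i$ and $i'$.

Consider the boundary of a thin neighborhood of the component containing the first of these cycles, after the removal of $Z$. Slide its crossings with edges into $Z$, and split it at repeated vertices. We obtain simple closed normal curves that meet $G$ only in $Z$. One of them crosses a fixed arc between the two cycles an odd number of times. By~\eqref{eq:star}, this curve bounds a disc meeting at most one hole, and this disc contains one of the two cycles together with its inside. This contradicts the choice of $\Delta_i$ or $\Delta_{i'}$.
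\end{claimproof}

Choose a routing $\Pp$ so that the graph $J$, formed by its paths and all layers $C'_{i,s}$ with $s<m'$, has as few edges as possible.

\begin{claim}\label{clm:tidy}
Let $s+w\leq m$. If some path of $\Pp$ visits $C'_{i,s}$ and later $C'_{i,s+w}$, then no path of $\Pp$ visits $C'_{i,s+w}$ and later $C'_{i,s}$.
\end{claim}
\begin{claimproof}
Take a subpath from $C'_{i,s}$ to $C'_{i,s+w}$ of a path of $\Pp$. It has an edge $e$ that lies between $C'_{i,s+Nk}$ and $C'_{i,s+Nk+1}$ and on neither of them. By minimality, $J-e$ contains no routing. So the network restricted to $J$ has a cut of capacity $n_0$ that contains $e$. Every path of $\Pp$, extended to the source and the sink, meets this cut exactly once.

The cut has fewer than $Nk$ vertices. Hence it avoids some layer $C^+$ with index in $[s,s+Nk]$ and some layer $C^-$ with index in $[s+Nk+1,s+w]$. Our path visits $C^+$ before $e$ and $C^-$ after $e$. So $C^+$ is on the source side of the cut and $C^-$ is on the sink side. A path visiting $C^-$ and later $C^+$ would meet the cut twice.
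\end{claimproof}

\begin{claim}\label{clm:core}
There is a subfamily $\Qq\subseteq\Pp$ that is $D$-scattered in $G^-$ and has exactly $|j_i|$ ends on each $R_i$.
\end{claim}
\begin{claimproof}
Call two paths of $\Pp$ \emph{neighbors} if, together with two arcs of the rings $R_i$, they bound a disc that contains no other path of $\Pp$ and no hole. This relation splits $\Pp$ into \emph{bundles}. Each bundle is linearly ordered, since $\Sigma$ is not an annulus. By Euler's formula, there are at most $3(b+g)$ bundles.

Discard the bundles with fewer than $(k+2)(D+1)$ paths. In total we discard fewer than $N$ paths. The sizes of the remaining bundles, divided by $N$, form a flow between the holes that respects the supplies and demands $|j_i|$ and falls short of the full value by less than $1$. By integrality, there is an integral flow of full value that uses only the remaining bundles, each at most $k$ times. From each bundle choose the corresponding number of paths, so that at least $D$ unchosen paths of the bundle lie between any two of them and on either side of them. A path of $G^-$ joining two chosen paths then meets at least $D$ unchosen paths, so its length is more than $D$.
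\end{claimproof}

We now assemble the solution. Apply Lemma~\ref{lem:stubs} at every hole. Consider a path $Q\in\Qq$ from $R_i$ to $R_{i'}$. Let $u$ be its first vertex on $C'_{i,1}$ and let $v$ be its last vertex on $C'_{i',1}$. Call the subpath from $u$ to $v$ the \emph{core} of $Q$. The \emph{outer stub} of $Q$ in $A_i$ is the subpath that starts at the last vertex on $C'_{i,m}$ preceding $u$ and ends at $u$. Its outer stub in $A_{i'}$ is defined symmetrically. The outer stubs in $A_i$ are at distance more than $D$ from $R_i$, so they are $D$-scattered in $A_i$.

In every $A_i$ with $j_i\neq0$, apply Lemma~\ref{lem:annulus} to the stubs and the outer stubs. We obtain $|j_i|$ paths across $A_i$. As in the case of an annulus, together with the caps they form a family that is $d$-scattered in $A_i$. Concatenating these paths with the cores and adding the caps, we obtain $k$ walks from $S$ to $T$. It remains to check that they are $d$-scattered in $G$.

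Call a vertex \emph{deep} if it lies inside $C'_{i,2w+1}$ for some $i$. Claim~\ref{clm:tidy} has two consequences. To see them, suppose $j_i>0$; the case $j_i<0$ is symmetric. Some path of $\Pp$ leaves $R_i$, so no path of $\Pp$ moves inward from a layer $C'_{i,s}$ to $C'_{i,s+w}$, for $s+w\leq m$.
\begin{enumerate}[label=(\roman*)]
\item No core meets $C'_{i,w+1}$ or anything inside it. This also holds if $j_i=0$, because a path reaching this ring would have to move both inward and outward.
\item Once an outer stub, traversed outward, has reached $C'_{i,2w+1}$, it never returns to $C'_{i,a}$. Hence every vertex of a path across $A_i$ that is not deep lies on the outer stub with which this path ends.
\end{enumerate}

Let $x$ and $y$ be vertices of different walks at distance at most $d$. If neither is deep, then by (ii) they lie on different paths of $\Qq$, and a shortest path between them lies in $G^-$. This contradicts Claim~\ref{clm:core}. So suppose that $x$ lies inside $C'_{i,2w+1}$. As $w>d$, a shortest path from $x$ to $y$ lies inside $C'_{i,w+1}$. By (i), the vertices $x$ and $y$ then belong to different members of the $d$-scattered family constructed in $A_i$, a contradiction. Replacing each walk by a path contained in it completes the proof.
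\end{proof}

Our main result is now an easy consequence.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:few}, we may assume that $|S|=|T|=k$. Draw $G$ in a closed surface of Euler genus at most $g$. For every vertex of $S\cup T$, make a small hole in an incident face, touching the drawing only in this vertex. The resulting surface has at most $2k$ holes, so it is one of finitely many, and Lemma~\ref{lem:surface} applies.
\end{proof}

\end{document}
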